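\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\BP}{\mathit{BP}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}

\begin{document}

\title[Classes above the $v_2$--line]
{Classes above the $v_2$--line in the Adams spectral sequence are
$v_1$--periodic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Adams spectral sequence, vanishing line, image of $J$}
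\subjclass[2020]{55T15, 55Q45, 55Q50}

\begin{abstract}
We show that for any prime $p$ and any finite spectrum $X$, a nonzero
element of $\pi_kX$ of Adams filtration greater than $k/(2p^2-2)$ plus a
constant survives $K$--localization. The slope is best possible.
\end{abstract}

\maketitle

\section{Introduction}\label{sec-intro}

Theorem~\ref{thm-main} below answers a question about the upper part of the
classical Adams spectral sequence.

Fix a prime $p$ and localize all spectra at $p$. Put
\[
q=2p-2,\qquad m=\frac1{2p^2-2}.
\]
In the Adams chart for the sphere, the image of $J$ runs along a line of
slope $1/q$, and the $\beta$--family runs along a line of slope $m$. One
expects to find nothing but $v_1$--periodic homotopy above the second line.
The problem of locating the true boundary goes back to Mahowald's work on
the image of $J$ \cite{mahowald-j}. It matters outside homotopy theory
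because geometric arguments often bound the Adams filtration of an
obstruction from below, and one then wants to recognize the obstruction by
$K$--theory; see \cite{boundaries,inertia}.

We measure the boundary as follows. Let $L_1$ denote localization at
$p$--local complex $K$--theory.

\begin{definition}
For a finite spectrum $X$, let $\Gamma_p(X,k)$ be the largest Adams
filtration of a nonzero element in the kernel of
$\pi_kX\to\pi_kL_1X$, or $-\infty$ if the kernel is zero.
\end{definition}

For $X=S^0$ and $k>0$ this is essentially the function $\Gamma_p(k)$ of
Burklund, Hahn and Senger \cite[Definition 6.1]{inertia}. Several upper
bounds are known for it. Davis and Mahowald \cite{davis-mahowald} obtained
slope $3/10$ at $p=2$, with a logarithmic error. At odd primes Gonz\'alez
\cite{gonzalez} obtained slope $(2p-1)/\bigl(q(p^2-p-1)\bigr)$, and Andrews
\cite{andrews} computed the spectral sequence above a line of slope
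$1/(p^2-p-1)$. Burklund \cite[Appendix B]{boundaries} reached slope
$m(2p-1)/q$, with error $o(k)$. For spectra of type~$1$ there is the theory
of $v_1$--banded vanishing lines \cite{boundaries,chang}, which rests on a
thick subcategory argument and so says nothing directly about the sphere.

We prove that the expected slope is correct, and that the error is bounded.

\begin{theorem}\label{thm-main}
For every prime $p$ and every finite spectrum $X$ there is a number $b$ so
that
\[
\Gamma_p(X,k)\le \frac{k}{2p^2-2}+b\qquad\text{for all }k .
\]
\end{theorem}

\begin{remark}\label{remark-main}
\begin{itemize}\item[]
\item[(a)] For large $k$ the map $\pi_kL_1X\to\pi_kL_{K(1)}X$ is an
isomorphism, so $L_{K(1)}$ could be used in place of $L_1$.
\item[(b)] The proof uses the thick subcategory theorem, and we get no
estimate for $b$.
\end{itemize}
\end{remark}

There are two ways in which one might hope to go further, and neither is
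possible. First, the slope cannot be lowered. At any prime, Hopkins and
Smith \cite[\S4]{hopkins-smith} construct a type~$2$ spectrum with a
non-nilpotent self-map whose Adams filtration is $m$ times its degree; take
$X$ to be its endomorphism spectrum. When $p\ge5$ the sphere itself is an
example. The element $\beta_t\in\pi_{t/m-2p}S^0$ is nonzero and factors
through the $t$th power of the $v_2$--self-map of $V(1)$, so it dies in
$L_1S^0$ and has filtration at least $t$.

Second, the analogous statement one height up is false: the kernel of
$\pi_*S^0\to\pi_*L_2S^0$ does not lie below a line of slope $1/(2p^3-2)$.
This can be read off from known calculations. Let $p\ge5$ and
$t=(p-1)p^n$. In the Adams--Novikov $E_2$--term the product
$\alpha_1\beta_t$ is nonzero and is a multiple of $\gamma_{p^n/p^n,p^n}$
\cite{mrw}, \cite[5.4.8]{ravenel-green}. It lies on the $3$--line, so it is
nonzero in homotopy. It vanishes in the $E(2)$--based $E_2$--term, whose
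next possible filtration in that stem is $2p+1$, above the vanishing line
at filtration $6$ \cite{hovey-sadofsky}. So $\alpha_1\beta_t$ dies in
$L_2S^0$, although it has Adams filtration greater than $t$ and lies in
stem $t/m-3$.

Here is the plan of the proof. Above the line of slope $m$, the Adams
$E_2$--term contains a great many $v_1$--periodic classes which have to
cancel. What we need is a bound on the lengths of the differentials that
cancel them, independent of the stem. There is such a bound in the
algebraic Novikov spectral sequence, but it is hard to carry it to the
Adams spectral sequence, especially at $p=2$. We change the filtration
instead. We combine the Adams tower with the Adams--Novikov tower, giving
each step of the latter extra weight. In the resulting tower the short
algebraic differentials come before all of the topological ones. The price
is that many more classes now lie above the line of slope $m$; the
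nilpotence theorem, in the form of the thick subcategory theorem, shows
that this affects only the intercept.

Several ingredients are due to others. The passage from a vanishing region
at $E_r$ to a generic condition on maps in a tower is the method of
Hopkins, Palmieri and Smith \cite{hps}. Comparing the two towers in order
to compute $v_1$--periodic homotopy is an idea of Miller \cite{miller}. At
odd primes the algebraic result of Section~\ref{sec-algebra} is close to
Andrews's calculation \cite{andrews}; we give a different proof, which also
covers $p=2$. A localization of synthetic spectra like the one in
Section~\ref{sec-proof} is used at odd primes in \cite{intersections}.

\section{Windows in towers}\label{sec-towers}

This section contains the formal part of the argument. It adapts
\cite[\S\S2--3]{hps} to vanishing regions which may be bounded above.

A \emph{tower} $F$ is a sequence of spectra $F^n$, for $n\in\Z$, with maps
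$g\colon F^{n+1}\to F^n$. We write $F^{-\infty}$ for its colimit. For
$n\le n'$ the \emph{window} $F[n,n']$ is the cofiber of
$F^{n'+1}\to F^n$. The structure maps induce
$g^r\colon F[n,n']\to F[n-r,n'-r]$, and the spectral sequence of the tower
has
\[
E_{r+1}^{k,n}(F)=\im\bigl(g^r\colon\pi_kF[n,n+r]\to\pi_kF[n-r,n]\bigr).
\]
The same definitions apply to towers of chain complexes.

\begin{lemma}\label{lemma-windows}
\begin{itemize}\item[]
\item[\textup{(a)}] If $E_{r+1}^{k,j}(F)=0$ for $n\le j\le n'-r$, then
$g^r$ is zero on $\pi_kF[n,n']$.
\item[\textup{(b)}] Let $F_1\to F\to F_2$ be a cofiber sequence of towers.
If $g^{r}$ is zero on $\pi_kF_2[n,n']$ and $g^{r'}$ is zero on
$\pi_kF_1[n-r,n'-r]$, then $g^{r+r'}$ is zero on $\pi_kF[n,n']$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Suppose that $x_j\in\pi_kF[j,n']$ with $n\le j\le n'-r$. By hypothesis
$x_j$ maps to zero in $\pi_kF[j-r,j]$. So its image in $\pi_kF[j-r,n']$
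comes from some $x_{j+1}\in\pi_kF[j+1,n']$. Starting with an arbitrary
$x_n$, we get a sequence of classes, all with the same image in
$\pi_kF[n-r,n']$. The last of them comes from $F^{j}/F^{n'+1}$ with
$j>n'-r$, so it maps to zero in $\pi_kF[n-r,n'-r]$.

(b) If $x\in\pi_kF[n,n']$, then $g^rx$ lifts to $\pi_kF_1[n-r,n'-r]$, and
$g^{r'}$ kills the lift.
\end{proof}

We will use the following two conditions on a tower.
\begin{itemize}
\item[(U)] There are $r$ and $b$ so that $g^r$ is zero on $\pi_kF[n,n']$
whenever $n-k\ge mk+b$.
\item[(L)] There are $r$ and $b$ so that $g^r$ is zero on $\pi_kF[n,n']$
whenever $k\ge b$ and $n'-k\le k/2q-b$.
\end{itemize}
Both are preserved by suspension, by shifting the index $n$, by retracts
and, by Lemma~\ref{lemma-windows}(b), by extensions. In particular, for a
fixed tower $F$, the finite spectra $X$ for which $F\wedge X$ satisfies (U)
form a thick subcategory, and likewise for (L). Also, suppose that some
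power of $g$, as a map of towers, factors through a shift of a tower
satisfying one of the conditions. Then $F$ satisfies the same condition.

The two regions overlap, because $m<1/2q$. This has the following
consequence.

\begin{lemma}\label{lemma-overlap}
Let $F_1\to F\to F_2$ be a cofiber sequence of towers in which $F_1$
satisfies \textup{(U)} and $F_2$ satisfies \textup{(L)}. There is a number
$b$ with the following property. If $k\ge b$, and if
$x\in\pi_kF^{-\infty}$ maps to zero in $\pi_kF_2^{-\infty}$ and lifts to
$F^n$ for some $n\ge k+mk+b$, then $x$ lifts to $F^n$ for every $n$.
\end{lemma}

\begin{proof}
Choose integers $r$ and $b_0$ which work in both conditions, and put
$n=\lceil k+mk\rceil+b_0+r$. If $b$ is large enough, then $x$ lifts to some
$\tilde x\in\pi_kF^n$, and (L) applies to $\pi_{k+1}F_2[n_0,n-1]$ for all
$n_0<n$.

The image of $\tilde x$ in $\pi_kF_2^n$ dies in some $\pi_kF_2^{n_0}$, so
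it is the boundary of a class $y\in\pi_{k+1}F_2[n_0,n-1]$. Since $g^ry=0$,
the class $g^r\tilde x$ maps to zero in $\pi_kF_2^{n-r}$. It therefore
lifts to some $z\in\pi_kF_1^{n-r}$. By (U), the image of $g^rz$ in
$\pi_kF_1[n-2r,n']$ is zero for every large $n'$. So $g^rz$ lifts to
$F_1^{n'+1}$, and $x$ lifts to $F^{n'+1}$.
\end{proof}

\section{Mixing the Adams and Adams--Novikov towers}\label{sec-mixed}

We use the category of $H\F_p$--synthetic spectra, with unit $\one$, and we
begin by recalling what we need from \cite[\S4]{pstragowski} and
\cite[\S9]{boundaries}.

There is a symmetric monoidal functor $\nu$ from spectra to synthetic
spectra. It takes finite spectra to compact dualizable objects, and it
preserves those cofiber sequences which are short exact in mod $p$
homology. We index the bigraded spheres by stem and filtration, so that
$\nu S^k=S^{k,0}$ and $\Sigma\one=S^{1,-1}$. There is a class
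$\tau\in\pi_{0,-1}\one$. Inverting it gives a symmetric monoidal,
colimit-preserving functor to spectra, with $\tau^{-1}\nu X=X$. The group
$\pi_{k,s}(\nu X/\tau)$ is the Adams $E_2$--term of $X$ in stem $k$ and
filtration $s$. A map of finite spectra has Adams filtration at least $s$
if and only if it is the $\tau$--inversion of a synthetic map of filtration
$s$.

For a synthetic spectrum $M$, let $M(t)$ be the spectrum of maps
$S^{0,t}\to M$, so that $\pi_kM(t)=\pi_{k,t-k}M$. These spectra form a
tower with colimit $\tau^{-1}M$, and $\tau$ induces the structure map of
the tower \cite[Appendix C]{galois}.

The Adams spectral sequence for $\BP$ collapses, and its filtration is the
one by powers of $I=(p,v_1,v_2,\dots)$. Hence $\pi_{**}\nu\BP$ is the Rees
ring
\[
R=R_0[q_1,q_2,\dots],\qquad R_0=\Z_{(p)}[\tau,q_0]/(\tau q_0-p).
\]
Here $\tau q_i$ is the Hazewinkel generator $v_i$, and $q_i$ has filtration
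$1$. The groups $R(M)=\pi_{**}(\nu\BP\otimes M)$ form a comodule over the
Hopf algebroid $(R,R[t_1,t_2,\dots])$. Modulo $\tau$ this Hopf algebroid is
given by the Hopf algebra $P=\F_p[t_1,t_2,\dots]$, dual to the algebra of
reduced powers, and its coaction on $Q=\F_p[q_0,q_1,\dots]$:
\begin{equation}\label{eqn-coaction}
\eta_R(q_n)=\sum_{i=0}^n q_i\,t_{n-i}^{p^i}.
\end{equation}

Let $B$ be the fiber of $\one\to\nu\BP$, so that
$\Sigma B=\nu(\BP/S^0)$. Let $K^\sigma=\nu\BP\otimes B^{\otimes\sigma}$ be
the cofiber of $B^{\otimes(\sigma+1)}\to B^{\otimes\sigma}$. The groups
\[
C^{\sigma}_{u,a}(M)=\pi_{u,a}(\Sigma^\sigma K^\sigma\otimes M)
\]
form the normalized cobar complex of $R(M)$. We call $u$ the internal
degree and $a$ the filtration. Note that
\begin{equation}\label{eqn-index}
\pi_k(K^\sigma\otimes M)(t)=C^\sigma_{u,a}(M),
\qquad\text{where } u=k+\sigma,\quad a=t-u.
\end{equation}
For fixed $u$, multiplication by $\tau$ makes the complexes $C_{u,a}(M)$
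into a tower indexed by $a$. We write $C^\sigma[a,a']$ for the terms of its
windows, and $E_r^{\sigma,u,a}(M)$ for its spectral sequence. This is the
algebraic Novikov spectral sequence. We only use it when $R(M)$ is
$\tau$--torsion free, and then $E_1=\Ext_P(\F_p,R(M)/\tau)$ and each window
is a quotient $C_{u,a}/C_{u,a'+1}$.

Now consider the contravariant diagram on $\Z\times\N$ given by
\[
G(t,\sigma)=(B^{\otimes\sigma}\otimes M)(t).
\]
For an upward closed subset $U$ of $\Z\times\N$, let $G(U)$ be the colimit
of $G$ over $U$.

\begin{definition}
The \emph{mixed tower} of $M$ is
\[
F^nM=G\bigl(\{(t,\sigma): t+5\sigma\ge n\}\bigr).
\]
\end{definition}

This is an exact functor of $M$, we have $F^{-\infty}M=\tau^{-1}M$, and
$\tau$ induces the structure map $g$.

The construction $U\mapsto G(U)$ takes unions to pushouts. So for
$U'\subset U$, the cofiber of $G(U')\to G(U)$ depends only on the
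difference $S=U\setminus U'$, and we call it $G(S)$. If $S'$ is upward
closed in $S$, there is a cofiber sequence
$G(S')\to G(S)\to G(S\setminus S')$. If no two points of $S$ are
comparable, then $G(S)$ is the wedge of its values on the points of $S$. On
a row $[t,t']\times\{\sigma\}$ the value is a window of the tower of
$K^\sigma\otimes M$. On a rectangle with two rows, the boundary map from
one row to the other induces the cobar differential $d$.

The next lemma is the reason for the weight $5$. Algebraic differentials of
length at most $4$ occur in the mixed tower before anything which involves
three rows.

\begin{lemma}\label{lemma-mixed}
Suppose that $R(M)$ is $\tau$--torsion free. Fix $k$ and $n$, and assume
that
\[
E_5^{\sigma,\,k+\sigma,\,n-k-6\sigma}(M)=0\qquad\text{for all }\sigma\ge0.
\]
Then $E_{10}^{k,n}(FM)=0$.
\end{lemma}

\begin{proof}
Let $W$, $W_0$ and $W'$ be the sets on which $t+5\sigma$ lies in
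$[n,n+9]$, in $\{n\}$ and in $[n-9,n]$, respectively. We must show that
\[
\pi_kG(W)\to\pi_kG(W_0)\to\pi_kG(W')
\]
is zero. Take $x\in\pi_kG(W)$. No two points of $W_0$ are comparable, so
the image of $x$ in $\pi_kG(W_0)$ is a finite sum of classes $x_\sigma$,
one for each point $(n-5\sigma,\sigma)$. We show that each $x_\sigma$ dies
in $\pi_kG(W')$. Fix $\sigma$, and put $t=n-5\sigma$ and $a=n-k-6\sigma$.
By \eqref{eqn-index}, $x_\sigma$ lies in $C^\sigma[a,a]$, in internal
degree $k+\sigma$.

The points of $W$ which are at most $(t+4,\sigma+1)$ form the set
\[
[t,t+4]\times\{\sigma\}\ \cup\ [t-5,t+4]\times\{\sigma+1\}.
\]
Projecting $x$ to this set, we obtain a lift $z\in C^\sigma[a,a+4]$ of
$x_\sigma$ such that $dz$ maps to zero in $C^{\sigma+1}[a-5,a+4]$. There is
no $\tau$--torsion, so $dz=0$ already in $C^{\sigma+1}[a,a+4]$. Since $E_5$
vanishes, the image of $x_\sigma$ in $C^\sigma[a-4,a]$ is $dy$ for some
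$y\in C^{\sigma-1}[a-4,a]$. If $\sigma=0$ this says that $x_\sigma=0$.

If $\sigma>0$, then the points of $W'$ which are at least $(t-4,\sigma-1)$
form the set
\[
S=[t-4,t+5]\times\{\sigma-1\}\ \cup\ [t-4,t]\times\{\sigma\}.
\]
The boundary map from the first of these rows to the second is the
surjection $C^{\sigma-1}[a-4,a+5]\to C^{\sigma-1}[a-4,a]$ followed by $d$.
So $x_\sigma$ dies in $\pi_kG(S)$. The set $S$ is upward closed in $W'$, so
$x_\sigma$ dies in $\pi_kG(W')$.
\end{proof}

Finally we compare the mixed tower with the Adams tower.

\begin{lemma}\label{lemma-compare}
Let $X$ be a finite spectrum.
\begin{itemize}
\item[\textup{(a)}] The tower $F(M\otimes\nu X)$ satisfies \textup{(U)} if
and only if $FM\wedge X$ does.
\item[\textup{(b)}] There is a number $N$ so that every element of
$\pi_kX$ of Adams filtration at least $s$ lifts to
$F^{k+s-N}\one\wedge X$.
\item[\textup{(c)}] An element of $\pi_kX$ which lifts to
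$F^n\one\wedge X$ for all $n$ is zero.
\end{itemize}
\end{lemma}

\begin{proof}
The synthetic spectra $\nu X$ and $\one\wedge X$ are compact, and both
become $X$ when $\tau$ is inverted. So for some $N$ there are maps in both
directions between them, lowering filtration by $N$ and lifting the
identity of $X$, whose composites are $\tau^{2N}$. By exactness,
$F(M\wedge X)=FM\wedge X$. This proves (a). It also proves (b), since an
element of filtration $s$ lifts to $\nu X(k+s)$, which maps to
$F^{k+s}\nu X$.

For (c), note that if $Z$ is $c$--connective, then $\nu Z(t)$ is
$(c-1)$--connective for all $t$. Indeed, in stems less than $c-1$
multiplication by $\tau$ is bijective on $\pi_{**}\nu Z$. It follows that
$B^{\otimes\sigma}(t)$ is $(\sigma-1)$--connective. Take $M=\one$, fix a
large $\sigma_0$, and let
\[
U_1=\{t\ge n-5\sigma_0\},\qquad U_2=\{\sigma\ge\sigma_0\}.
\]
The map $F^n\one\to S^0$ factors through $G(U_1\cup U_2)$. The cofiber of
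$G(U_1)\to G(U_1\cup U_2)$ is the cofiber of
$B^{\otimes\sigma_0}(n-5\sigma_0)\to\tau^{-1}B^{\otimes\sigma_0}$, so it is
$(\sigma_0-1)$--connective. If $\sigma_0$ is large in terms of $k$ and $X$,
our element therefore lifts to $G(U_1)\wedge X=\one(n-5\sigma_0)\wedge X$
for all $n$. Hence it lifts to $\nu X(t)$ for all $t$. So it has infinite
Adams filtration, and it is zero because $\pi_kX$ is finitely generated.
\end{proof}

\section{The algebraic Novikov spectral sequence at height one}
\label{sec-algebra}

In this section we study the comodule $q_1^{-1}R/q_0^\infty$. It is
$\tau$--torsion free, and its cobar complex is concentrated in internal
degrees $u=qw$. We call $w$ the \emph{weight}, and $w-a$ the \emph{depth}.

\begin{proposition}\label{prop-algebra}
In the algebraic Novikov spectral sequence of $q_1^{-1}R/q_0^\infty$, we
have $E_5^{\sigma,qw,a}=0$ whenever
\[
w\ge40,\qquad w-a\ge w/3+1,\qquad w-a\ge\sigma+4.
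\]
\end{proposition}

We first replace the cobar complex by a much smaller one. Let
$a_i=(p^i-1)/(p-1)$, so that $a_1=1$ and $a_{i+1}=pa_i+1$. Let $i_0$ be $1$
if $p$ is odd and $2$ if $p=2$. For $w\ge0$ define integers
$\xi_i=\xi_i(w)$ by
\begin{alignat*}{2}
\xi_1&=\frac{(1+p)^w-1}{p} &\qquad&\text{if $p$ is odd},\\
\xi_1&=\frac{1-(-1)^w}{2},\quad \xi_2=\frac{5^w-1-4\xi_1}{8}
&&\text{if }p=2,\\
\xi_{i+1}&=\frac{\xi_i^p-\xi_i}{p} &&\text{for }i\ge i_0 .
\end{alignat*}
All of these vanish when $w=0$. If $w>0$ and $\ell=\ord_p(w)+1$, then
\begin{equation}\label{eqn-xi}
p\nmid\xi_\ell,\qquad p\mid\xi_i\ \text{ for }i<\ell,\qquad
\ord_p(\xi_i)=\ell-i\ \text{ for }i_0\le i\le\ell .
\end{equation}
Define elements of $R_0$ by
\[
\lambda_i=q_0^{a_i}\xi_i,\qquad
\mu_i=q_0^{(p-1)a_i}(\xi_i^{p-1}-1),\qquad
\tau_i=\begin{cases}\tau& i\ge i_0,\\ 0& i<i_0.\end{cases}
\]
Then $\lambda_i\mu_i=\tau_i\lambda_{i+1}$.

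Let $T=R_0[q_0^{-1}]/R_0$. In filtration $-j<0$ this is a cyclic group of
order $p^j$ generated by $q_0^{-j}$. It is zero in other filtrations, and
$\tau q_0^{-j}=pq_0^{-j-1}$. Define a complex
\begin{equation}\label{eqn-small}
\begin{gathered}
A=T\otimes\Lambda(h_1,h_2,\dots)\otimes\Z[b_1,b_2,\dots],\\
d=\sum_i\lambda_ih_i+\sum_i b_i(\mu_i\partial_i-\tau_i\partial_{i+1}).
\end{gathered}
\end{equation}
Here $\partial_i$ is contraction with $h_i$. The generators $h_i$ and $b_i$
have cohomological degrees $1$ and $2$, and filtrations $-a_i$ and $-pa_i$.
Only finitely many terms of $d$ are nonzero on any given element, because
$T$ is $q_0$--power torsion.

\begin{lemma}\label{lemma-model}
For $w>0$, the algebraic Novikov spectral sequence of
$q_1^{-1}R/q_0^\infty$ in weight $w$ is isomorphic to the spectral sequence
of $A$. Depth $j$ in the former corresponds to filtration $-j$ in the
latter.
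\end{lemma}

\begin{proof}
We connect the two complexes by maps of $\tau$--torsion free complexes,
each of which is a quasi-isomorphism modulo $\tau$.

\emph{Step 1: numerical polynomials.} Let $\cN$ be the ring of polynomials
$f\in\Q[y]$ with $f(1+p\Z_{(p)})\subset\Z_{(p)}$. It is a bialgebra with
$y$ grouplike, and it has the $\Z_{(p)}$--basis
$\binom{(y-1)/p}{j}$, $j\ge0$. Filter $\Q[y]$ by the least $p$--adic
valuation of a coefficient, so that the associated graded ring is
$\F_p[q_0^{\pm1},y]$. Up to a unit, the $j$th basis element has leading
term $(y-1)^j/q_0^{e(j)}$, where $e(j)=j+\ord_p(j!)$. These leading terms
are linearly independent over $\F_p[q_0]$. So the Rees ring $\cO$ of $\cN$
is a bialgebra which is free over $R_0$. Put
\[
s_i=(y-1)^{p^{i-1}}/q_0^{a_i}\in\cO/\tau .
\]
If $j=\sum j_ip^{i-1}$ with $0\le j_i<p$, then $e(j)=\sum j_ia_i$. We also
have $s_i^p=q_0s_{i+1}$. Hence
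\[
\cO/(\tau,q_0)=\F_p[s_1,s_2,\dots]/(s_i^p),
\]
and the $s_i$ are primitive in this quotient.

\emph{Step 2: change of rings.} Map $\BP_*\BP$ to $\Q[v^{\pm1},y]$ by
$v_1\mapsto v$ and $\eta_R(v_1)\mapsto vy$, sending $v_i$ and $\eta_R(v_i)$
to zero for $i\ge2$. The image lies in $\cN[v^{\pm1}]$: for
$r\in\Z_p^\times$, the specialization $y=r^{p-1}$ classifies a strict
isomorphism obtained by rescaling the $r$--series, and this is integral.
Give $v$ filtration $1$. The coefficients of the two logarithms map to
$v^{a_i}/p^i$ and $(vy)^{a_i}/p^i$, which have filtration $a_i-i\ge0$. The
$t_i$ are integral polynomials in these coefficients, so the map preserves
filtrations.

Passing to Rees rings, we get a map from our cobar complex to the cobar
complex of $\cO$ with coefficients in $T[q_1^{\pm1}]$, where $q_1$ has
coaction $q_1\otimes y$. (The element $y$ acts invertibly because it is $1$
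modulo $q_0$.) Modulo $\tau$, the class $t_1$ maps to $q_1s_1$. By
\eqref{eqn-coaction}, $q_0t_{i+1}+q_1t_i^p$ maps to zero, so $t_i$ maps to
$\pm q_1^{a_i}s_i$.

Both complexes are $q_0$--power torsion and $q_0$--divisible. To see that
the map is a quasi-isomorphism modulo $\tau$, it is therefore enough to
check this on the kernel of $q_0$. There it induces the map
\[
\Ext_P\bigl(\F_p,\F_p[q_1^{\pm1},q_2,\dots]\bigr)\to
\Ext_{P/(t_i^p)}\bigl(\F_p,\F_p[q_1^{\pm1}]\bigr).
\]
By \eqref{eqn-coaction}, the assignment $q_{i+1}\mapsto q_1t_i^p$
identifies the comodule on the left with the one coinduced from the right.
So this is a change-of-rings isomorphism, as in \cite{miller}. Thus in
weight $w$ we may use the cobar complex $\Omega(R_0y^w,\cO,T)$, with
filtration shifted by $w$.

\emph{Step 3: a resolution.} For $r\in1+p\Z$, the operator
$\psi^rf(y)=f(ry)$ is a comodule endomorphism of $\cN$. Let $\hat D_i$ be
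the operator on $\Q[y]$ given by $y^j\mapsto p^{a_i}\xi_i(j)y^j$. If $p$ is
odd, then $\hat D_1=\psi^{1+p}-1$. If $p=2$, then $\hat D_1=1-\psi^{-1}$
and $\hat D_2=\psi^5-1-2\hat D_1$. For $i\ge i_0$ we have
$\hat D_{i+1}=\hat D_i^p-p^{(p-1)a_i}\hat D_i$. So every $\hat D_i$ is a
comodule endomorphism of $\cN$. It raises filtration by $a_i$, and so
defines an endomorphism $D_i$ of $\cO$ of filtration $a_i$.

Let $J=\cO\otimes_{R_0}T\otimes\Lambda(h_i)\otimes\Z[b_i]$. Give it the
differential \eqref{eqn-small}, with $D_i$ in place of $\lambda_i$ and
$D_i^{p-1}-q_0^{(p-1)a_i}$ in place of $\mu_i$. The sums are again finite
on each element. This is a complex of extended comodules, and we claim that
the unit $T\to J$ is a quasi-isomorphism modulo $\tau$.

As before it suffices to work modulo $(\tau,q_0)$. There $D_i$ is
determined by its composite with the counit. Since $e(j)$ is strictly
increasing, $s_i$ is the only basis monomial of filtration $-a_i$. In
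$\cO/\tau$ we have $D_is_i=\xi_i(p^{i-1})y^{p^{i-1}}$, and
$\xi_i(p^{i-1})$ is a unit by \eqref{eqn-xi}. So modulo $(\tau,q_0)$ the
operator $D_i$ is a unit times $\partial/\partial s_i$. The complex is then
the tensor product of the standard periodic resolutions of $\F_p$ over the
Hopf algebras $\F_p[s_i]/(s_i^p)$. This proves the claim.

We conclude that the maps
\[
\Omega(R_0y^w,\cO,T)\longrightarrow\operatorname{Tot}\Omega(R_0y^w,\cO,J)
\longleftarrow R_0y^w\,\square_{\cO}\,J
\]
are quasi-isomorphisms modulo $\tau$. Since $D_i$ acts on $y^w$ by
$\lambda_i$, the complex on the right is $A$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-algebra}]
Let $\ell=\ord_p(w)+1$. We use the word depth for minus the filtration in
$A$.

The \emph{level} of a monomial in the $h_i$ and $b_i$ is the smallest index
occurring in it, or $\ell$ if no smaller index occurs. The monomials of
level at most $i$ span a subcomplex $A_{\le i}$. Let
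$A_i=A_{\le i}/A_{\le i-1}$. By \eqref{eqn-xi}, every term of $d$ which
lowers the level is divisible by $\tau$. So $A/\tau$ is the direct sum of
the complexes $A_i/\tau$.

Put $\Lambda_i=\Lambda(h_{i+1},h_{i+2},\dots)\otimes\Z[b_i,b_{i+1},\dots]$,
and write $T[c]$ for the kernel of $c$ on $T$. For $i<\ell$ the element
$\mu_i$ is a unit times $q_0^{(p-1)a_i}$, while $\lambda_\ell$ is a unit
times $q_0^{a_\ell}$. Define
\[
Z_i=T[\mu_i]\otimes h_i\Lambda_i\quad(i<\ell),\qquad
Z_\ell=T[\lambda_\ell]\otimes\Lambda_\ell .
\]
For $j>i$, both $\lambda_j$ and $\mu_j$ are divisible by $q_0^{a_{i+1}}$,
and so they annihilate $Z_i$. It follows that $Z_i$ is a subcomplex of
$A_i$, with differential
\[
-\sum_{j\ge i}\tau_jb_j\partial_{j+1}.
\]
The quotient $A_i/Z_i$ is contractible. Indeed, for $i<\ell$ it is the sum
of $(T/T[\mu_i])\otimes h_i\Lambda_i$ and $T\otimes b_i\Lambda_i$, and the
component of $d$ from the first summand to the second is the isomorphism
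$\mu_ib_i\partial_i$. For $i=\ell$ the same argument applies, using
$\lambda_\ell h_\ell$.

If $i\ge i_0$, then the differential of $Z_i$ is $\tau$ times a Koszul
differential on $\Lambda_i$, whose homology is spanned by $1$. So
$E_2(A_i)$ is concentrated in degree $1$ and has dimension $(p-1)a_i$ if
$i<\ell$, and it is concentrated in degree $0$ and has dimension $a_\ell$
if $i=\ell$.

Let $A'=A/A_{\le i_0-1}$. We claim that
\begin{equation}\label{eqn-claim}
E_4(A')=0\quad\text{in depths at least } w/3 .
\end{equation}
If $\ell<i_0$, then $A'=0$, so assume that $\ell\ge i_0$. The group
$E_1(A')$ is the sum of the $E_1(A_i)$ for $i\ge i_0$, and $d_1$ respects
the filtration by level. Hence $E_2(A')$ is finite, is concentrated in
degrees $0$ and $1$, and has Euler characteristic
\[
a_\ell-\sum_{i_0\le i<\ell}(p-1)a_i=a_{i_0}+\ell-i_0 .
\]
In degree $0$ and depth $j$, the complex $A'$ is generated by $q_0^{-j}$.
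For $i_0\le i\le\ell$, the coefficient of $h_i$ in $d(q_0^{-j})$ is a unit
times $p^{\ell-i}q_0^{a_i-j}$. If $j>a_i+\ell-i$, this is not divisible by
$\tau^{\ell-i+1}$ in $T$. Therefore
\begin{equation}\label{eqn-zero-line}
E_{\ell-i+1}(A')=0\quad\text{in degree $0$ and depths greater than }
a_i+\ell-i .
\end{equation}
Taking $i=i_0$, we see that $E_\infty(A')$ has dimension at most
$a_{i_0}+\ell-i_0$ in degree $0$. By the Euler characteristic it is zero in
degree $1$.

Now take $i=\max(i_0,\ell-3)$ in \eqref{eqn-zero-line}. We have
$w\ge p^{\ell-1}$ and $w\ge40$, so $a_i+\ell-i\le w/4+3<w/3$. This proves
\eqref{eqn-claim} in degree $0$. A nonzero class of degree $1$ in $E_4$
supports no differential, so it must be hit by a class of degree $0$ and
greater depth which survives to $E_4$. So \eqref{eqn-claim} holds in degree
$1$ as well.

If $p$ is odd, then $A'=A$ and we are done. If $p=2$, we must account for
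the subcomplex $A_1$. Since $\tau_1=0$, the group $E_2(A_1)$ has as a basis
classes of the form $q_0^{-1}h_1^{\epsilon}h_2^{\epsilon'}b_1^{j}$. Such a
class in degree $\sigma$ has depth at most $\sigma+3$. Apply
Lemma~\ref{lemma-windows} to $A_1\to A\to A'$, with $r=3$ and $r'=1$. It
shows that $E_5(A)=0$ in degree $\sigma$ at any depth which is at least
$w/3+1$ and at least $\sigma+4$.
\end{proof}

\section{Chromatic layers and the proof of Theorem~\ref{thm-main}}
\label{sec-proof}

We now split the synthetic sphere into a part whose mixed tower satisfies
(U) and a part whose mixed tower satisfies (L).

The object $\nu(S^0/p)$ is the cofiber of a class $q_0\in\pi_{0,1}\one$
lifting $p$. The Adams self-map of $S^0/p$ induces $v_1^{e}$ on
$\BP$--homology and has Adams filtration $e$, where $e=1$ if $p$ is odd and
$e=4$ if $p=2$; see \cite{adams-j,chang}. Let $V$ be the cofiber of a lift
of it to a self-map of $\one/q_0$ of filtration $e$. Let $L$ be the finite
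localization \cite{miller-finite} which kills the tensor ideal generated by
$V$. It is smashing, and $V\otimes LM=0$ for all $M$. Since $\tau^{-1}V$ is
a finite spectrum of type~$2$, the spectrum $\tau^{-1}L\one$ is $L_1^fS^0$.
By the height one telescope theorem \cite{mahowald-bo,miller}, this is
$L_1S^0$.

Define
\[
M_0=q_0^{-1}\one,\qquad N_1=M_0/\one,\qquad M_1=LN_1,\qquad N_2=M_1/N_1 .
\]
The objects $M_0$ and $M_1$ are $L$--local and $N_2$ is $L$--acyclic, so
there are cofiber sequences
\begin{equation}\label{eqn-chromatic}
\Sigma^{-2}N_2\to\one\to L\one,\qquad
\Sigma^{-1}M_1\to L\one\to M_0 .
\end{equation}

\begin{lemma}\label{lemma-layers}
There are isomorphisms of comodules
\[
R(M_0)=q_0^{-1}R,\qquad R(M_1)=q_1^{-1}R/q_0^\infty,\qquad
R(N_2)=R/(q_0^\infty,q_1^\infty).
\]
\end{lemma}

\begin{proof}
The first is clear, and the third follows from the second. Since $\BP$ is
an $E_4$--ring \cite{basterra-mandell}, multiplication by $q_1$ is a map of
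$\nu\BP$--modules. The groups $R/q_0$ are concentrated in even stems, so a
module endomorphism of $\nu\BP/q_0$ of even degree is determined by its
value on $1$. They are also $\tau$--torsion free. Hence the lifted Adams
map induces multiplication by $q_1^e$, and
$\nu\BP\otimes V\simeq\nu\BP/(q_0,q_1^e)$.

It follows that $q_1^{-1}R(M)=0$ for every $L$--acyclic $M$, and so
$q_1^{-1}R(N_1)=q_1^{-1}R(M_1)$. It also follows that $q_1$ acts invertibly
on $R(M_1/q_0)$. As $M_1$ is a colimit of shifts of the objects
$M_1/q_0^j$, the element $q_1$ acts invertibly on $R(M_1)$.
\end{proof}

All three of these comodules are $\tau$--torsion free, so
Lemma~\ref{lemma-mixed} applies to them.

\begin{lemma}\label{lemma-lower}
For every finite spectrum $X$, the tower $F(L\one)\wedge X$ satisfies
\textup{(L)}.
\end{lemma}

\begin{proof}
By \eqref{eqn-chromatic} and the closure properties of (L), it is enough to
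treat $FM_0$ and $FM_1$.

By \eqref{eqn-coaction}, $q_0^{-1}Q$ is the extended $P$--comodule on
$\F_p[q_0^{\pm1}]$. So $E_1^{\sigma,u,a}(M_0)=0$ for $u>0$. By
Lemma~\ref{lemma-mixed}, $E_{10}^{k,n}(FM_0)=0$ for $k>0$.

For $M_1$, suppose that $k\ge40q$ and $n-k\le k/2q$. Let $\sigma\ge0$, and
suppose that $k+\sigma=qw$ and $a=n-k-6\sigma$. Then $w\ge40$ and
$w-a\ge w/2+6\sigma$, so Proposition~\ref{prop-algebra} applies. By
Lemma~\ref{lemma-mixed}, $E_{10}^{k,n}(FM_1)=0$.

In both cases Lemma~\ref{lemma-windows}(a) gives (L).
\end{proof}

For the other half we need a standard supply of test spectra. Given any
number $D$, there is a nontrivial finite spectrum $Y$, with torsion free
homology concentrated in even degrees, and there is a number $c$, so that
\begin{equation}\label{eqn-smith}
\Ext_P^{\sigma,u}(\F_p,H_*Y)=0\qquad\text{whenever } u-\sigma<D\sigma-c .
\end{equation}
To obtain $Y$, apply J.~Smith's idempotent construction
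\cite[\S4]{hopkins-smith}, \cite[Appendix C]{ravenel-orange} to a large
complex projective space. This gives a summand of a smash power whose
Margolis homology vanishes for any prescribed finite set of the
differentials $P^s_t$ in the dual of $P$. Then \eqref{eqn-smith} is the
vanishing theorem of Miller and Wilkerson \cite{miller-wilkerson}. See also
\cite[\S4]{mathew}.

\begin{lemma}\label{lemma-upper}
For every finite spectrum $X$, the tower $FN_2\wedge X$ satisfies
\textup{(U)}.
\end{lemma}

\begin{proof}
Choose $Y$ as above, with $D=6/m$. The module $R(\nu Y)$ is free over $R$,
so $R(N_2\otimes\nu Y)$ is $\tau$--torsion free, and its reduction modulo
$\tau$ is
\[
Q/(q_0^\infty,q_1^\infty)\otimes H_*Y .
\]
The first factor has a basis of monomials in which $q_0$ and $q_1$ have
negative exponents and the other $q_i$ have nonnegative exponents. Such a
monomial, of filtration $a$ and internal degree $u'$, satisfies
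$a\le mu'$. In particular the part in filtration $a$ is bounded below, and
filtering it by internal degree gives trivial comodules as quotients.

So if $E_1^{\sigma,u,a}(N_2\otimes\nu Y)\ne0$, then $u=u'+u''$, where
$a\le mu'$ and $\Ext_P^{\sigma,u''}(\F_p,H_*Y)\neq0$. By
\eqref{eqn-smith}, $6\sigma\le m(u''-\sigma)+mc$. Adding the two
inequalities gives
\[
a+6\sigma\le m(u-\sigma)+mc .
\]
By Lemma~\ref{lemma-mixed}, $E_{10}^{k,n}(F(N_2\otimes\nu Y))=0$ whenever
$n-k>mk+mc$. Lemmas~\ref{lemma-windows}(a) and \ref{lemma-compare}(a) now
show that $FN_2\wedge Y$ satisfies (U).

The finite spectra with this property form a thick subcategory, and it
contains $Y$, which has nonzero rational homology. By the thick subcategory
theorem \cite[Theorem 7]{hopkins-smith}, it contains every finite spectrum.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
From \eqref{eqn-chromatic} we get a cofiber sequence of towers
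\[
\Sigma^{-2}FN_2\wedge X\to F\one\wedge X\to F(L\one)\wedge X .
\]
On colimits the second map is $X\to L_1X$. By Lemmas~\ref{lemma-upper} and
\ref{lemma-lower}, we may apply Lemma~\ref{lemma-overlap}; let $b$ be the
number it provides, and let $N$ be as in Lemma~\ref{lemma-compare}(b).

Suppose that $k\ge b$, and that $x\in\pi_kX$ dies in $L_1X$ and has Adams
filtration at least $mk+b+N$. By Lemma~\ref{lemma-compare}(b), $x$ lifts to
$F^n\one\wedge X$ for some $n\ge k+mk+b$. By Lemma~\ref{lemma-overlap} it
lifts for every $n$, and by Lemma~\ref{lemma-compare}(c) it is zero. So
$\Gamma_p(X,k)\le mk+b+N$ for $k\ge b$.

Only finitely many $k<b$ have $\pi_kX\ne0$. For each of these the kernel of
$\pi_kX\to\pi_kL_1X$ is finite, so $\Gamma_p(X,k)<\infty$. Increasing the
constant takes care of them.
\end{proof}

\end{document}
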